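\documentclass[11pt]{article}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand{\K}{{\cal K}}
\newcommand{\El}{{\cal E}}
\newcommand{\Hk}{{\cal H}}
\newcommand{\tr}{\mathop{\rm tr}\nolimits}
\newcommand{\Tr}{\mathop{\rm Trans}\nolimits}
\newcommand{\stat}[2]{\par\medskip\noindent{\bf #1.} {\sl #2}\par\medskip\noindent\ignorespaces}

\begin{document}

\title{Classification and endoscopic transfer modulo $\ell$\\ for the representations of $p$-adic classical groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The plan of this article comes from M{\oe}glin's classification of the discrete series of unitary groups \cite{M}. She counts representations without constructing them. Endoscopy splits the space $I_{cusp}$ of elliptic orbital integrals into stable pieces, each piece is read on a twisted linear group, and Jacquet modules, which commute with transfer, control the rest. We apply this idea to representations over $\overline{\mathbb F}_\ell$, which \cite{M} does not consider. The new ingredient is a formula for multiplicities modulo $\ell$ in terms of cuspidal functions.

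We take as known the tempered Langlands correspondence for classical groups, with its character identities (\cite{A3}, \cite{Mok}, \cite{KMSW}, \cite{Ish}, completed by \cite{AGIKMS}). Whatever these references assume about the weighted fundamental lemma is therefore assumed here.

Let $F$ be a finite extension of ${\mathbb Q}_p$, let $\ell\neq p$ be an odd prime, and put $R=\overline{\mathbb F}_\ell$. Vign\'eras showed that the irreducible $R$-representations of $GL(n,F)$ are classified by the Weil--Deligne representations over $R$ with nilpotent monodromy (\cite{V2}, \cite{V3}). The problem is to find the analogue for the classical groups. The banal primes are treated in \cite{DHKM2}. For the other primes, the cuspidal representations have been constructed when $p\neq2$ \cite{KS}, and some groups of rank one are understood (\cite{Ku}, \cite{HV}). In general even the number of irreducible representations with a given semisimple parameter was, as far as I know, undetermined. The difficulty is that reduction modulo $\ell$ creates cuspidal representations that are not supercuspidal, and these need not lift.

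We solve this counting problem. Let $G$ be any pure inner form of $Sp(2n)$, $SO(2n+1)$ or $U(n)$. There is no condition on $p$, on the depth, or on the odd prime $\ell\ne p$. Enhanced parameters $(\phi,\epsilon)$ over $R$ are defined just as over ${\mathbb C}$ (\ref{param}). Each $\phi$ has a canonical lift $\phi^\natural$ to characteristic zero (\ref{lift}). This lift is tempered, so $(\phi,\epsilon)$ determines an irreducible tempered representation $\pi(\phi^\natural,\epsilon)$. The main result (\ref{main}) is:

\medskip
{\sl The reductions modulo $\ell$ of the representations $\pi(\phi^\natural,\epsilon)$ form a basis of the rational Grothendieck group of the $R$-representations of finite length of $G$.}
\medskip

In particular, every irreducible $R$-representation is a rational combination of reductions. We also show that endoscopic transfer descends modulo $\ell$. This expresses the reduction of any integral standard module in our basis, with coefficients in ${\mathbb Z}[1/2]$ that are computed on the twisted linear group (\ref{transfermod}). Finally we obtain a bijection between irreducible $R$-representations and enhanced parameters, compatible with reduction. For unitary and odd orthogonal groups it respects the semisimple parameters of Fargues and Scholze, so it gives the exact size of their fibres modulo $\ell$ (\ref{count}).

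For example, take $G=Sp(2)$ and suppose that the residual cardinality $q$ is $-1$ modulo $\ell$. Let $\eta$ be the unramified quadratic character. The semisimple parameter $\eta\oplus1\oplus\eta$ underlies two parameters. The one with zero monodromy has two enhancements and the one with regular monodromy has one. The corresponding principal series has indeed three distinct constituents: the trivial representation and two cuspidal ones.

The main result is a $p$-adic analogue, with rational coefficients, of the basic sets of Geck and Hiss \cite{GH}. The use of Brauer characters to reduce a transfer modulo $\ell$ is due to Dat, for the Jacquet--Langlands correspondence \cite{Da}. Ciubotaru and He \cite{CH} proved trace Paley--Wiener theorems for traces with values in $R$, when $\ell$ does not divide the order of the Weyl group. Such traces only see multiplicities modulo $\ell$. To recover the multiplicities themselves we expand $\ell^k$-th powers into cyclic words, a device familiar from the study of ranks of projective modules over group rings (\cite{Ba}, \cite{Li}).

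Some things are not proved here. The bijection is not shown to be canonical; that would follow if the decomposition matrix, or its Aubert dual, were unitriangular. We do not show that the basis is a ${\mathbb Z}$-basis. Even orthogonal groups appear only as endoscopic groups.

\section{Definitions}

\subsection{Groups and parameters\label{param}}
Let $E=F$, or let $E/F$ be the quadratic extension defining the unitary group. Put $\Omega=\overline{\mathbb Q}_\ell$ and fix an isomorphism $\Omega\simeq{\mathbb C}$. Let $\Lambda$ be the ring of integers of the maximal unramified extension of ${\mathbb Q}_\ell$; it contains $q^{1/2}$. We write $\nu$ for the absolute value of $E$, and $\rho^*$ for the dual of a representation $\rho$ of $W_E$, conjugated if $E\neq F$. ``Self-dual'' refers to this operation.

A {\sl segment} over $\Omega$ or $R$ is a pair $\delta=(\rho,a)$, where $\rho$ is an irreducible smooth representation of $W_E$ and $a\geq1$. Its dimension is $a\dim\rho$, and $\delta^*=(\rho^*,a)$. A self-dual $\rho$ has a sign $b(\rho)$, which is $+$ in the (conjugate) orthogonal case. We put $b(\delta)=(-1)^{a-1}b(\rho)$.

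A {\sl parameter of sign $b$} is a finite multiset $\phi=\phi^*$ of segments in which the self-dual segments of sign $-b$ have even multiplicity. Its {\sl type} $t$ records its dimension, its sign and, if $E=F$ and $b=+$, its determinant. We identify quadratic characters over $R$ and over $\Omega$. The parameter is {\sl discrete} if it is a sum of distinct self-dual segments of sign $b$. Its semisimplification is
$$\lambda_\phi=\bigoplus_{(\rho,a)\in\phi}\bigl(\rho\nu^{(a-1)/2}\oplus\rho\nu^{(a-3)/2}\oplus\cdots\oplus\rho\nu^{(1-a)/2}\bigr).$$
Let $A_\phi$ be the ${\mathbb F}_2$-vector space with basis the distinct self-dual segments of sign $b$ in $\phi$. If $\phi'\subset\phi$ is a parameter of sign $b$, let $z_{\phi'}\in A_\phi$ be its vector of multiplicities.

The groups $Sp(2n)$, $SO(2n+1)$ and $U(n)$ have types $(2n+1,+,1)$, $(2n,-)$ and $(n,(-1)^{n-1})$. A sign $e$ labels the pure inner form $G$, with $e=+$ for $Sp(2n)$. An {\sl enhanced parameter} of $G$ is a parameter $\phi$ of the type of $G$, together with a character $\epsilon:A_\phi\to\{\pm1\}$ such that $\epsilon(z_\phi)=e$.

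The centre of $G$ is compact. Its standard Levi subgroups are the groups $GL(m_1,E)\times\cdots\times GL(m_r,E)\times G_0$, where $G_0$ belongs to the same series and has the same sign $e$.

\subsection{Reduction modulo $\ell$\label{red}}
Let $G_N^+=GL(N,E)\rtimes\{1,\theta\}$, where $\theta$ is the pinned involution that induces $\pi\mapsto\pi^*$. The letter $\Gamma$ denotes $G$ or $G_N^+$. Correspondingly, $\Gamma^\flat$ denotes $G$ or the coset $GL(N,E)\theta$. For $G_N^+$ we use only the $\theta$-stable standard parabolic subgroups, extended by $\theta$. We write $i_M$ and $r_M$ for normalized induction and Jacquet restriction. The symbols $\times$ and $\rtimes$ have their usual meaning for induced representations.

Let $\K(\Gamma)$ be the Grothendieck group of integral $\Omega$-representations of finite length, tensored with $\Omega$. Let $\K_R(\Gamma)$ be the analogous space for $R$-representations. For $G_N^+$ we keep only the part on which twisting by the sign character of $\{1,\theta\}$ acts by $-1$. This part has a basis, well defined up to signs, indexed by the self-dual irreducible representations of $GL(N,E)$. Reduction modulo $\ell$ is a map $d:\K(\Gamma)\to\K_R(\Gamma)$.

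We use the following facts from \cite[ch.~II]{V1} and \cite{DHKM1}.
\begin{itemize}
\item The map $d$ commutes with $i_M$ and $r_M$, and all three preserve depth.
\item An irreducible $\Omega$-representation is integral if and only if its cuspidal support is integral.
\item Second adjointness holds over $\Lambda$.
\item The Hecke algebras over $\Lambda$ are finite over their centres.
\end{itemize}
Haar measures give pro-$p$ subgroups volumes that are powers of $p$. We write $\Hk$ for the convolution algebra of locally constant, compactly supported, $\Lambda$-valued functions.

An element of $\Gamma$ is {\sl compact} if it lies in a compact subgroup. Let $\Gamma_{\ell'}$ be the set of compact elements whose pro-order is prime to $\ell$, and let $1_{\ell'}$ be its characteristic function. In a faithful algebraic representation, these are the elements whose eigenvalues are units with residues of order prime to $\ell$. So $\Gamma_{\ell'}$ is open, closed and invariant under conjugation, as is the set of compact elements. A compact subgroup of $GL(m,F)$ is conjugate into $GL(m,{\cal O}_F)$. Hence there is an integer $c_0$ such that $g^{\ell^{c_0}}\in\Gamma_{\ell'}$ for every compact $g$.

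\subsection{Elliptic characters\label{ell}}
A function on $\Gamma^\flat$ is {\sl cuspidal} if its regular non-elliptic orbital integrals vanish. The elliptic elements of $\Gamma^\flat$ are compact. Let $I_{cusp}(\Gamma)$ be the space of orbital integrals of cuspidal functions. Let $\El(\Gamma)$ be the space of restrictions of virtual characters to the regular elliptic set of $\Gamma^\flat$. We recall three facts, all in characteristic zero.

(1) A function is cuspidal if its trace vanishes on all properly induced representations. On a connected group, having trace zero on all representations, having zero regular orbital integrals, and being a sum of commutators are equivalent (\cite{Ka}, \cite{KR}).

(2) The elliptic tempered virtual characters form a basis of $\El(\Gamma)$, and they separate the elements of $I_{cusp}(\Gamma)$. With the usual normalizations, $\El(\Gamma)$ and $I_{cusp}(\Gamma)$ are the same space of functions (\cite{Ka}, \cite{A1}, \cite{MW2}). A Bernstein component of $G$ contains only finitely many of these virtual characters. They are integral, because their cuspidal supports involve only half-integral twists of self-dual cuspidal representations.

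(3) There are integers $c_M$, with $c_\Gamma\neq0$, such that the operator
$$A=\sum_M c_M\,i_M r_M$$
kills all properly induced representations (\cite[\S5]{BDK}, \cite{Ro}). The same formula defines $A$ on $\K_R(\Gamma)$.

Multiplication by $1_{\ell'}$ preserves cuspidal functions. By (2), it therefore defines a projector $\tau$ of $\El(\Gamma)$.

\subsection{Decomposition of $I_{cusp}$\label{dec}}
In this subsection the parameters are over $\Omega$. We write $St(\delta)$ for the generalized Steinberg representation attached to $\delta$. A self-dual multiset $\phi$ of dimension $N$ gives a standard module $\tilde\pi_\phi$ of $G_N^+$, normalized by its Whittaker model.

Each type $t$ determines a quasi-split symplectic, special orthogonal or unitary group $G_t$. After a twist by a fixed character, the parameters of type $t$ become parameters of $G_t$. Let $\Theta_\phi$ be the corresponding stable standard character; for even orthogonal groups we make it invariant under the outer automorphism. Its twisted transfer is $\tilde\pi_\phi$.

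Let $\El(t)$ be the span of the restrictions to the elliptic set of the $\Theta_\phi$, with $\phi$ discrete of type $t$. These restrictions form a basis of $\El(t)$. The space $\El(t)$ consists of all the stable elements of $\El(G_t)$ that are invariant under the outer automorphism, when there is one. (The split group $SO(2)$ is not elliptic, and for it $\El(t)=0$.) In particular $\El(t)$ is stable under $\tau$. Twisted transfer gives an isomorphism
$$\bigoplus_{t,t'}\El(t)\otimes\El(t')\ \simeq\ \El(G_N^+),\eqno(1)$$
where $t$ has sign $+$, $t'$ has sign $-$, and the dimensions add up to $N$. It sends $\Theta_\phi\otimes\Theta_{\phi'}$ to a nonzero multiple of $\tilde\pi_{\phi\oplus\phi'}$. For unitary groups this is the main result of \cite{M}. For the general statement see \cite[2.1.1, 2.2.1]{A3} and \cite{Mok}.

Now consider $G$. Let $M(\phi,\epsilon)$ be the standard module of an enhanced parameter. If $\phi$ is tempered, it is the irreducible representation $\pi(\phi,\epsilon)$. The modules $M(\phi,\epsilon)$ with $\phi$ integral form a ${\mathbb Z}$-basis of the Grothendieck group of integral representations. For a decomposition $\phi=\phi_+\oplus\phi_-$ into parameters of the same sign, put
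$$\Theta(\phi_+,\phi_-)=\sum_\epsilon\epsilon(z_{\phi_-})\,M(\phi,\epsilon).$$
The character identities say that this is the endoscopic transfer of $\Theta_{\phi_+}\otimes\Theta_{\phi_-}$. We absorb the Kottwitz sign in the transfer and denote it by $\Tr$. We have
$$\Theta(\phi_-,\phi_+)=e\,\Theta(\phi_+,\phi_-),\qquad
\Theta(\phi_+\oplus\delta\oplus\delta^*,\phi_-)=St(\delta)\rtimes\Theta(\phi_+,\phi_-).\eqno(2)$$
The elliptic tempered virtual characters are the $\Theta(\phi_+,\phi_-)$ with both $\phi_\pm$ discrete. Therefore
$$\Tr:\ \bigoplus_{t_+,t_-}\El(t_+)\otimes\El(t_-)\longrightarrow\El(G)\eqno(3)$$
is surjective, and its kernel is spanned by the elements $x\otimes y-e\,y\otimes x$. The sum is over the ordered pairs of types that add up to the type of $G$.

\stat{Lemma}{The maps {\rm(1)} and {\rm(3)} commute with $\tau$.}
The value of a transfer at an element $g$ is a linear combination of the values of the stable character at the norms of $g$. In the ordinary case, $g$ and its norms have the same eigenvalues, apart from eigenvalues $\pm1$. In the twisted case the same holds for $g^2$, up to signs. Since $\ell$ is odd, $g$ lies in $\Gamma_{\ell'}$ if and only if its norms satisfy the same condition.

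\subsection{Transfer and Jacquet modules\label{jac}}
Let $S(t)\subset\K(G_N^+)$ be the span of the $\tilde\pi_\phi$ with $\phi$ integral of type $t$. We identify it with the span of the $\Theta_\phi$, so that $\Tr$ is defined on $S(t_+)\otimes S(t_-)$. Write $r_m$ for restriction to the Levi subgroup with a single block $GL(m,E)$, and $t-2m$ for the type whose dimension is smaller by $2m$. Transfer commutes with Jacquet modules (\cite[\S1.6]{M}, \cite{Hi}, \cite{MW1}, \cite[\S6]{Xu}). This means that
$$r_mS(t)\subset\K(GL(m,E))\otimes S(t-2m),\eqno(1)$$
$$r_m\Tr(x\otimes y)=\sum_{m_++m_-=m}(\times\otimes\Tr)(r_{m_+}x\otimes r_{m_-}y).\eqno(2)$$
In (2), the map $\times$ multiplies the two linear factors and $\Tr$ is applied to the other two.

\section{Linear groups modulo $\ell$}

\subsection{Canonical lifts\label{lift}}
An irreducible $R$-representation $\rho$ of $W_E$ has finite solvable image. Isaacs \cite{Is} proved that, for $\ell$ odd, an irreducible Brauer character of a finite solvable group has exactly one lift whose values lie in a cyclotomic field of conductor prime to $\ell$. Call this lift $\rho^\natural$.

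By uniqueness, $\rho^\natural$ does not depend on the finite quotient used, and $(\rho^*)^\natural=(\rho^\natural)^*$. An invariant form on $\rho^\natural$ can be scaled so that its reduction is nonzero. Hence $\rho$ and $\rho^\natural$ have the same sign when they are self-dual.

Put $(\rho,a)^\natural=(\rho^\natural,a)$, and extend this to multisets. The map $\phi\mapsto\phi^\natural$ is injective. It preserves types, discreteness, the group $A_\phi$ and the elements $z_{\phi'}$. The lift is integral and tempered, since each $\rho^\natural$ has finite image.

\subsection{Bases\label{bases}}
\stat{Proposition}{{\rm(i)} As $\phi$ runs over the multisets of segments over $R$ of dimension $N$, the classes $d\bigl(\times_{\delta\in\phi}St(\delta^\natural)\bigr)$ form a ${\mathbb Z}$-basis of the Grothendieck group of $R$-representations of $GL(N,E)$.

{\rm(ii)} The classes $d\tilde\pi_{\phi^\natural}$, for $\phi$ self-dual, form a ${\mathbb Z}$-basis of the twisted Grothendieck group. Those for which $\phi$ is a sum of distinct self-dual segments form a basis of the quotient of $\K_R(G_N^+)$ by the properly induced classes.}
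By \cite{V3}, sending $\rho$ to the reduction of the cuspidal representation attached to $\rho^\natural$ is a bijection onto the supercuspidal $R$-representations. Let $Z(\delta^\natural)$ be the Zelevinsky dual of $St(\delta^\natural)$, and put $I(\phi)=\times_{\delta\in\phi}Z(\delta^\natural)$. This is an irreducible unitary representation.

The classification of \cite{V2} and \cite[\S9]{MS} is a bijection $\phi\mapsto Z(\phi)$ onto the irreducible $R$-representations, and it satisfies $Z(\phi)^*=Z(\phi^*)$. The class $dI(\phi)$ contains $Z(\phi)$ exactly once. Its other constituents are of the form $Z(\phi')$, where $\phi'$ has the same supercuspidal support and is strictly smaller for a partial order.

So the classes $dI(\phi)$ form a ${\mathbb Z}$-basis. If $\phi=\phi^*$, extend $I(\phi)$ to $G_N^+$. Its reduction is $\pm Z(\phi)$ plus an integral combination of smaller self-dual $Z(\phi')$. These reductions therefore form a ${\mathbb Z}$-basis of the twisted group.

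The Aubert involution and its twisted version (\cite[\S3]{MW1}, \cite[App.~B]{AGIKMS}) are alternating sums of the operators $i_Mr_M$, so they commute with $d$. Up to sign they exchange $I(\phi)$ and $\times_{\delta\in\phi}St(\delta^\natural)$. This proves (i) and the first assertion of (ii).

Finally, $St(\delta^\natural)\rtimes\tilde\pi_{\phi^\natural}=\pm\tilde\pi_{(\delta\oplus\phi\oplus\delta^*)^\natural}$. Apply what we have just proved to the Levi subgroups. It shows that the properly induced classes are spanned by the basis vectors whose multiset contains some $\delta\oplus\delta^*$. The last assertion follows.

\section{Brauer characters}

\subsection{Two kinds of traces\label{traces}}
For an endomorphism $X$ of finite rank of an $R$-vector space, let $\beta(X)\in\Lambda$ be the sum of the Teichm\"uller lifts of its eigenvalues. If $\pi$ is an $R$-representation of finite length and $T$ is a square matrix over $\Hk$, put $\beta_\pi(T)=\beta(\pi(T))$. This is additive in $\pi$, but not in $T$.

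We also attach to $\pi$ a distribution $B_\pi$ on $\Gamma$, supported on $\Gamma_{\ell'}$. Let $J$ be a compact open subgroup and $K$ a normal open pro-$p$ subgroup of $J$. On $K$-invariant functions supported in $J\cap\Gamma_{\ell'}$, the distribution $B_\pi$ is integration against the Brauer character of the $J/K$-module $\pi^K$.

For $g\in J\cap\Gamma_{\ell'}$, the group generated by $g$ and $K$ has pro-order prime to $\ell$. So the definition does not change when $K$ shrinks. The local definitions glue to an invariant distribution, which takes values in $\Lambda$ on $\Hk$. For an integral representation $\Pi$ we have
$$B_{d\Pi}(f)=\tr\Pi(1_{\ell'}f).\eqno(1)$$
We extend $\beta_\pi$ and $B_\pi$ linearly to $\pi\in\K_R(\Gamma)$.

\subsection{Powers of a sum\label{neck}}
Put $L=\ell^k$. Let $a_1,\dots,a_h$ be elements of a ring. Choose one word $w$ in the $a_i$ in each cyclic class of primitive words whose length $|w|$ divides $L$, and put $w^\sharp=w^{L/|w|}$. Grouping the words of length $L$ into cyclic orbits gives
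$$(a_1+\cdots+a_h)^L=\sum_w|w|\,w^\sharp+\hbox{a sum of commutators}.\eqno(1)$$

\stat{Lemma}{{\rm(i)} Let $X$ be a square matrix over the integers of an extension of ${\mathbb Q}_\ell$ of ramification index $v$, and let $\bar X$ be its reduction. Then $\tr X^L\equiv\beta(\bar X^L)$ modulo $\ell^{k-c}$. The constant $c$ depends only on $v$, and $c=0$ if $v=1$.

{\rm(ii)} For square matrices $a_i$ over $R$, we have $\beta\bigl((\sum a_i)^L\bigr)\equiv\sum_w|w|\,\beta(w^\sharp)$ modulo $\ell^k$.}
After an unramified extension and a conjugation, $X=X_0+Y$. Here $X_0$ is triangular with Teichm\"uller diagonal, and $Y$ is divisible by a uniformizer. By (1), the difference $\tr X^L-\tr X_0^L$ is a sum of terms $|w|\tr w^\sharp$ in which $w$ involves $Y$. If $|w|=\ell^j$, such a term has valuation at least $j+\ell^{k-j}/v$. This proves (i).

For (ii), lift the $a_i$ to $\Lambda$ and take the trace of (1). Then apply (i), with $c=0$, to each term.

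\subsection{Eigenvalues near a non-compact element\label{cass}}
Let $\gamma\in G$ be non-compact. Deligne \cite{De} attaches to $\gamma$ a proper parabolic subgroup $P=MU$. Conjugation by $\gamma$ contracts $U$, is bounded on $M$, and expands the opposite radical $U_-$. There are arbitrarily small open pro-$p$ subgroups $K=K_-K_MK_+$, with factors in $U_-$, $M$ and $U$, such that
$$\gamma K_+\gamma^{-1}\subset K_+,\qquad\gamma K_M\gamma^{-1}=K_M,\qquad\gamma^{-1}K_-\gamma\subset K_-.$$
We may assume that $K$ has arbitrarily small normal subgroups with the same properties. It suffices to exponentiate the multiples of a suitable lattice in the Lie algebra. We have $(K\gamma K)^m=K\gamma^mK$.

The next lemma is a form of Casselman's theorem \cite{Ca} for eigenvalues.

\stat{Lemma}{Let $w\in\Hk$ be supported in $K\gamma K$. There is a square matrix $w_M$ over the Hecke algebra of $M$, with entries in $\Lambda$-valued functions supported in $\gamma K_M$, that has the following property. For every representation $V$ of finite length over $R$ or $\Omega$, the operators $w$ on $V$ and $w_M$ on $r_MV$ have the same nonzero eigenvalues, with multiplicities.}
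We use the unnormalized Jacquet module $\sigma=V_U$; the modulus character can be absorbed in $w_M$. Let $I$ be the space of smooth functions $\varphi:PK\to\sigma$ with $\varphi(px)=\sigma(p)\varphi(x)$. Since $K\gamma K=K_+K_M\gamma K$, the semigroup generated by $K$ and $\gamma$ acts on $I$ by right translations. The map $\alpha:V\to I$ given by $\alpha(v)(x)=\overline{xv}$ is equivariant.

Choose a normal subgroup $K'$ of $K$ as above, under which $w$ is bi-invariant, and let $e'$ be its idempotent. Restriction to $K_-$ identifies $I^{K'}$ with a finite sum of copies of $\sigma^{K'_M}$. On this sum $w$ acts by a matrix $w_M$ of the required form, independent of $\sigma$. It remains to see that $w$ is nilpotent on the kernel and the cokernel of $\alpha:V^{K'}\to I^{K'}$. Note that $w^m$ is a combination of elements $e'k_1\gamma^mk_2e'$ with $k_1,k_2\in K$.

Let $v$ be in the kernel. The finitely many vectors $k_2v$ are all killed by averaging over a large compact subgroup of $U$. For large $m$ this subgroup lies in $\gamma^{-m}K'\gamma^m$. Hence $e'k_1\gamma^mk_2v=0$.

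Now let $\varphi\in I^{K'}$, and take $m$ so large that $\gamma^{-m}K_-\gamma^m\subset K'$. For $x\in K_-$ we have $(\gamma^m\varphi)(x)=\sigma(\gamma^m)\varphi(1)$. By Jacquet's lemma, valid over $R$ as well \cite[II.3]{V1}, there is $v\in V^{K'}$ with $\bar v=\varphi(1)$. Then $\gamma^m\varphi=\alpha(\gamma^mv)$. Applying this to each $k_2\varphi$ shows that $w^m\varphi\in\alpha(V^{K'})$.

\subsection{Multiplicities and cuspidal functions\label{key}}
Fix an open pro-$p$ subgroup $K$ of $\Gamma$ and a $K$-bi-invariant element $T\in\Hk$. Consider the functor $V\mapsto(i_Mr_MV)^K$ on smooth $\Lambda[\Gamma]$-modules. It is a finite sum of functors that take the invariants of $r_MV$ under an open pro-$p$ group. By second adjointness it is representable. It is exact and commutes with direct sums, so the representing module is projective and finitely generated.

The element $T$ acts naturally on this functor. By Yoneda's lemma, there is a square matrix $T_M$ over $\Hk$ such that, over $R$ and over $\Omega$, the operator $T$ on $i_Mr_MV$ and the operator $T_M$ on $V$ have the same nonzero eigenvalues. Put
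$$f_k=\sum_Mc_M\,\bigl(\hbox{sum of the diagonal entries of }T_M^L\bigr)\in\Hk,\qquad L=\ell^k.$$
For a virtual representation $\Pi$ in characteristic zero, we have
$$\tr\Pi(f_k)=\tr(A\Pi)(T^L).\eqno(1)$$
By \ref{ell}, the restriction of $f_k$ to $\Gamma^\flat$ is cuspidal.

\stat{Proposition}{Let $\pi\in\K_R(\Gamma)$. Suppose either that $\pi$ is in the image of $d$, or that $\Gamma=G$ and $r_M\pi$ is in the image of $d$ for every proper $M$. Then
$$\beta_{A\pi}(T^{\ell^k})-B_\pi(1_{\ell'}f_k)$$
tends to $0$, $\ell$-adically, as $k$ tends to infinity.}
In this proof, $\equiv$ means congruence modulo $\ell^{k-c}$, with $c$ independent of $k$. Fix $k$.

We first choose a neighbourhood $Y_\gamma$ of each $\gamma\in\Gamma$.
\begin{itemize}
\item If $\gamma$ is compact, $Y_\gamma=\gamma K_\gamma$, where $K_\gamma$ is an open pro-$p$ group normalized by $\gamma$.
\item If $\gamma$ is not compact, we require that no product of between $1$ and $L$ elements of $Y_\gamma$ be compact.
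\end{itemize}
When $\Gamma=G$ we ask for more in the second case. For a standard parabolic subgroup $P$, let $X_P$ be the set of elements whose Deligne parabolic is conjugate to $P$. These sets are open, closed, invariant and disjoint. We take for $Y_\gamma$ a double coset as in \ref{cass}, so small that these products all lie in the same $X_P$ as $\gamma$.

Write each $T_M$ as a sum of matrices $a_i$. Each $a_i$ is to have a single nonzero entry, a multiple of the characteristic function of a coset $g_iK'$. The products of at most $L$ elements of the support of $T_M$ form a compact set. So, if $K'$ is small enough, every word of length at most $L$ in the $a_i$ is supported in a single $Y_\gamma$.

Apply \ref{neck} to each $T_M$. A word whose nonzero entry is off the diagonal contributes nothing, and we regard the other words as elements of $\Hk$. We obtain a finite family of words $w$, with integers $n_w$ taken among the $c_M$, such that
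$$f_k=\sum_wn_w|w|\,w^\sharp+\hbox{commutators},\qquad
\beta_{A\pi}(T^L)\equiv\sum_wn_w|w|\,\beta_\pi(w^\sharp).\eqno(2)$$
Call $w$ compact or non-compact according to the nature of its $\gamma$. Multiplication by the characteristic function of an open and closed invariant set preserves sums of commutators. So we may cut the first identity of (2) along any such set.

{\sl The compact words.} We claim that
$$|w|\,\beta_\pi(w^\sharp)\equiv|w|\,B_\pi(1_{\ell'}w^\sharp),\eqno(3)$$
uniformly in $w$. If $L/|w|<\ell^{c_0}$, both sides are $\equiv0$. Otherwise $w^\sharp$ is supported in $\gamma^{L/|w|}K_\gamma\subset\Gamma_{\ell'}$.

In this second case, let $J$ be the compact group generated by $\gamma$ and $K_\gamma$. Let $J'$ be a small normal open pro-$p$ subgroup of $J$. By Brauer's theorem, the $J/J'$-module of $J'$-invariants of any constituent of $\pi$ is an integral combination of reductions of lattices over $\Lambda[\mu_{\ell^{c_0}}]$. The same combination of the traces of $w^\sharp$ on these lattices computes the right side of (3). The ramification of this ring is fixed, so \ref{neck}(i), with exponent $L/|w|$, gives (3).

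Summing (3), we see that the compact words contribute $B_\pi(1_{\ell'}f_k)$ to (2). It remains to show that the non-compact words contribute $\equiv0$.

{\sl The non-compact words, when $\pi=d\Pi$.} The constituents of $\Pi$ have lattices over a fixed finite extension of ${\mathbb Z}_\ell$. By \ref{neck}(i), the contribution is $\equiv\sum n_w|w|\tr\Pi(w^\sharp)$, summed over the non-compact words. This is the trace of $\Pi$ on the non-compact part of $f_k$. It is zero, because $f_k$ is cuspidal on $\Gamma^\flat$.

{\sl The non-compact words, when $\Gamma=G$.} Fix a proper standard $P=MU$, and consider the words whose $\gamma$ lies in $X_P$. After conjugating each of them, we may assume that $(P,M)$ is the pair attached to its $\gamma$. Write $r_M\pi=d\sigma$, with $\sigma$ independent of $k$. By \ref{cass} and \ref{neck}(i), these words contribute $\equiv\tr\sigma(h)$, where
$$h=\sum_wn_w|w|\,\bigl(\hbox{sum of the diagonal entries of }w_M^{L/|w|}\bigr).$$
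For every $\Omega$-representation $V$ of finite length, \ref{cass} also gives
$$\tr(r_MV)(h)=\tr V(1_{X_P}f_k)=0.\eqno(4)$$

The function $h$ is supported in the open set $M^+$ of elements of $M$ whose Deligne pair is $(P,M)$. The conjugation map $G\times M^+\to G$ is a submersion, and two elements of $M^+$ that are conjugate in $G$ are conjugate in $M$. On $M^+$, the characters of $V$ and $V_U$ agree \cite{Ca}. So we can transport $h$ to a function $h'$ on $G$ with two properties. First, $\tr V(h')=\tr(r_MV)(h)$ for all $V$. Second, the regular orbital integrals of $h'$ on $M^+$ are nonzero multiples of those of $h$.

By (4) and \ref{ell}(1), these orbital integrals vanish. Hence $\tr\sigma(h)=0$. This completes the proof.

\stat{Corollary}{Let $\pi$ satisfy the hypothesis of the proposition. Suppose that $B_\pi(1_{\ell'}f_k)=0$ for every $K$-bi-invariant $T$ and every $k$. Then no irreducible representation with $K$-fixed vectors occurs in $A\pi$.}
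Suppose that $\pi_0$ is such a representation and occurs in $A\pi$. By the Jacobson density theorem, we can choose $T$ to act as an idempotent of rank one on $\pi_0$, and as zero on the other constituents of $A\pi$. Then $\beta_{A\pi}(T^{\ell^k})$ is the coefficient of $\pi_0$, for every $k$. By the proposition, this coefficient is zero.

\subsection{Virtual lifting\label{virtual}}
\stat{Theorem}{The map $d:\K(G)\to\K_R(G)$ is surjective.}
We argue by induction on the rank. By \ref{bases}(i), we may assume the result for all proper Levi subgroups. Then every element of $\K_R(G)$ satisfies the hypothesis of \ref{key}.

Let $\pi$ be irreducible of depth $r$. Choose $K$ so that every irreducible $R$-representation of depth at most $r$ has $K$-fixed vectors. By \ref{key}(1), the traces of the functions $f_k$ vanish outside a finite set of Bernstein components, and this set depends only on $K$. By \ref{ell}(2), as $T$ and $k$ vary, the $f_k$ span a finite-dimensional subspace of $I_{cusp}(G)$. The $1_{\ell'}f_k$ therefore span a finite-dimensional subspace ${\cal U}$ as well.

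The invariant distribution $B_\pi$ defines a linear form on ${\cal U}$, by \ref{ell}(1). By \ref{ell}(2), this form is the trace of some $\Pi\in\K(G)$. By \ref{traces}(1), the distribution $B_{\pi-d\Pi}$ vanishes on ${\cal U}$.

The corollary of \ref{key} now shows that $A(\pi-d\Pi)$ has no constituent of depth at most $r$. Let $\Pi'$ be the part of $\Pi$ of depth at most $r$. Then $A\pi=dA\Pi'$. Now $A\pi-c_G\pi$ is properly induced, so it is in the image of $d$. Hence $\pi$ is in the image of $d$.

\subsection{The elliptic quotient\label{quot}}
Let $\overline\K_R(\Gamma)$ be the quotient of $\K_R(\Gamma)$ by the properly induced classes. For $\Pi\in\K(\Gamma)$, let $\tau\Pi\in\tau\El(\Gamma)$ be the restriction of its character to the elliptic elements of $\Gamma_{\ell'}$.

\stat{Theorem}{If $\tau\Pi=0$, then $A\,d\Pi=0$. The rule $d\Pi\mapsto\tau\Pi$ defines an isomorphism
$$\overline\K_R(\Gamma)\simeq\tau\El(\Gamma).$$}
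The function $1_{\ell'}f_k$ is cuspidal on $\Gamma^\flat$ and is supported in $\Gamma_{\ell'}$. So $\tau\Pi=0$ implies $B_{d\Pi}(1_{\ell'}f_k)=0$, for all choices of $K$, $T$ and $k$. The corollary of \ref{key} gives the first assertion.

The map $d$ is surjective for $\Gamma$ and for its Levi subgroups, by \ref{bases} and \ref{virtual}. By \ref{traces}(1), $\tau\Pi$ depends only on $d\Pi$. It is zero when $\Pi$ is properly induced. So the map is well defined. It is surjective by \ref{ell}(2). It is injective by the first assertion, since $c_\Gamma\neq0$.

\section{The basic set}
From now on, unless we say otherwise, parameters are over $R$.

\subsection{The stable elliptic part\label{stable}}
\stat{Proposition}{The elements $\tau\Theta_{\phi^\natural}$, for $\phi$ discrete of type $t$, form a basis of $\tau\El(t)$.}
Let $\phi$ run over the sums of distinct self-dual segments, of total dimension $N$. By \ref{bases}(ii) and \ref{quot}, the $\tau\tilde\pi_{\phi^\natural}$ form a basis of $\tau\El(G_N^+)$. By \ref{dec}, this space is the direct sum of the spaces $\tau\El(t)\otimes\tau\El(t')$.

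Each basis vector lies in a single summand, which is found by separating the segments of $\phi$ according to their sign. So the basis vectors that lie in a given summand form a basis of it. We apply this to the summands in which one of the two types has dimension $0$.

\subsection{The elliptic part for $G$\label{ellG}}
Consider the pairs $(\phi_+,\phi_-)$ of discrete parameters whose types add up to the type of $G$. Choose one pair in each orbit under exchange of the two terms. If $e=-1$, omit the pairs with $\phi_+=\phi_-$. Let ${\cal B}(G)$ be the resulting family of virtual representations $\Theta(\phi_+^\natural,\phi_-^\natural)$.

\stat{Proposition}{The reductions of the elements of ${\cal B}(G)$ form a basis of $\overline\K_R(G)$.}
The projector $\tau$ commutes with the map \ref{dec}(3). So $\tau\El(G)$ is the quotient of $\bigoplus\tau\El(t_+)\otimes\tau\El(t_-)$ by the relations $x\otimes y=e\,y\otimes x$. By \ref{stable}, the family $\tau{\cal B}(G)$ is a basis of this quotient. We conclude by \ref{quot}.

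\subsection{Classification\label{main}}
\stat{Theorem}{As $(\phi,\epsilon)$ runs over the enhanced parameters of $G$ over $R$, the classes $d\pi(\phi^\natural,\epsilon)$ form a basis of the Grothendieck group of $R$-representations of $G$, tensored with ${\mathbb Q}$.}
These classes have integer coordinates, so we may work in $\K_R(G)$.

We first change basis. Fix $\phi$. By Fourier inversion, we may replace the $\pi(\phi^\natural,\epsilon)$ by the sums $\sum_\epsilon\epsilon(s)\pi(\phi^\natural,\epsilon)$, where $s$ runs over representatives of $A_\phi/\langle z_\phi\rangle$. There are no such sums if $z_\phi=0$ and $e=-1$.

There is a unique way to write
$$\phi=\bigoplus_{i=1}^r(\delta_i\oplus\delta_i^*)\oplus\phi_+\oplus\phi_-,$$
with $\phi_\pm$ discrete and $z_{\phi_-}=s$, up to reordering the $\delta_i$ and replacing them by their duals. Indeed, let $\delta$ be a basis element of $A_\phi$. It belongs to $\phi_-$ exactly when its coordinate in $s$ is $1$, and the parity of its multiplicity in $\phi$ then decides whether it belongs to $\phi_+$. Replacing $s$ by $s+z_\phi$ exchanges $\phi_+$ and $\phi_-$.

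By \ref{dec}(2), the family to be studied is therefore, up to signs,
$$d\bigl(St(\delta_1^\natural)\times\cdots\times St(\delta_r^\natural)\rtimes\Theta\bigr),\qquad\Theta\in{\cal B}(G_0).\eqno(1)$$
Here the $\delta_i$ are taken up to order and duality, and (1) is unchanged by these operations.

The family (1) spans $\K_R(G)$. This follows by induction on the rank from \ref{ellG} and \ref{bases}(i).

Suppose that there is a nontrivial linear relation. Write it as $\sum_Mi_Mx_M=0$, with one standard Levi subgroup $M$ in each conjugacy class. Here $x_M$ is a combination of tensors
$$dSt(\delta_1^\natural)\otimes\cdots\otimes dSt(\delta_r^\natural)\otimes d\Theta.$$
The Weyl group $W(M)$ permutes these tensors, by permuting and dualizing the $\delta_i$, and $x_M$ involves at most one tensor from each orbit. By \ref{bases}(i) and \ref{ellG}, the set of all these tensors is a basis of the quotient $\overline\K_R(M)$.

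Choose $M$ with $x_M\neq0$ and with the smallest possible number $r$ of linear blocks. Apply $r_M$ and project to $\overline\K_R(M)$. In the geometric lemma, a term coming from $x_{M'}$ survives this projection only if $M$ is contained in a conjugate of $M'$. By the minimality of $r$, this forces $M'=M$. We obtain
$$\sum_{w\in W(M)}w\,x_M=0\quad\hbox{in }\overline\K_R(M).$$
Since $W(M)$ permutes a basis, and $x_M$ meets each orbit at most once, this gives $x_M=0$. That is a contradiction.

\section{Transfer modulo $\ell$\label{transfermod}}
Let $\psi$ be an integral parameter over $\Omega$, of type $t$. By \ref{bases}(ii), there are unique integers $n(\psi,\phi)$ such that
$$d\tilde\pi_\psi=\sum_\phi n(\psi,\phi)\,d\tilde\pi_{\phi^\natural}.$$

\stat{Theorem}{{\rm(i)} The integer $n(\psi,\phi)$ is zero unless $\phi$ is a parameter of type $t$.

{\rm(ii)} Let $\psi_+$ and $\psi_-$ be integral parameters whose types add up to the type of $G$. Then
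$$d\Theta(\psi_+,\psi_-)=\sum_{\phi_+,\phi_-}n(\psi_+,\phi_+)\,n(\psi_-,\phi_-)\;d\Theta(\phi_+^\natural,\phi_-^\natural).$$

{\rm(iii)} The reduction of any integral representation of $G$ of finite length is a combination of the $d\pi(\phi^\natural,\epsilon)$ with coefficients in ${\mathbb Z}[1/2]$.}
We prove (i) by induction on the dimension. By \ref{stable}, we can subtract from $\tilde\pi_\psi$ a combination of the $\tilde\pi_{\phi^\natural}$ of type $t$ and obtain $x\in S(t)$ with $\tau x=0$. By \ref{quot}, the class $dx$ is a combination of the $i_M\,d\,r_Mx$ with $M$ proper. By \ref{jac}(1), the induction hypothesis and \ref{bases}(i), these lie in the span of the $d\tilde\pi_{\phi^\natural}$ of type $t$.

For (ii), it is enough to prove the following. If $x\in S(t_+)$, $y\in S(t_-)$, and $dx=0$ or $dy=0$, then $\Pi=\Tr(x\otimes y)$ satisfies $d\Pi=0$.

We argue by induction on the rank of $G$. Since $d$ commutes with Jacquet modules, \ref{jac}(2) and the induction hypothesis give $d\,r_m\Pi=0$ for all $m\geq1$. Hence $A\,d\Pi=c_G\,d\Pi$. On the other hand, $\tau x=0$ or $\tau y=0$, so $\tau\Pi=0$ by \ref{dec}. By \ref{quot}, we have $A\,d\Pi=0$. Thus $d\Pi=0$.

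Assertion (iii) follows from (ii) by Fourier inversion on the $2$-groups $A_\psi$, since the standard modules form a ${\mathbb Z}$-basis.

\section{The number of irreducible representations\label{count}}
Let ${\mathfrak Z}$ be the centre of the category of smooth $\Lambda[G]$-modules. It acts on each irreducible $R$-representation by a character. By \cite{DHKM1}, only finitely many irreducible $R$-representations have a given character. All the constituents of the reduction of an integral irreducible representation have the same character.

\stat{Theorem}{There is a bijection $(\phi,\epsilon)\mapsto\bar\pi(\phi,\epsilon)$ from the enhanced parameters of $G$ over $R$ onto the irreducible $R$-representations of $G$, such that $\bar\pi(\phi,\epsilon)$ is a constituent of the reduction of $\pi(\phi^\natural,\epsilon)$.}
Consider the matrix of the multiplicities of the irreducible $R$-representations in the classes $d\pi(\phi^\natural,\epsilon)$. It is block diagonal according to the characters of ${\mathfrak Z}$. By \ref{main}, each block is a finite invertible square matrix. In each block, a nonzero term in the expansion of the determinant gives the bijection.

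\medskip
Fargues and Scholze \cite{FS} attach a semisimple parameter to every irreducible representation over $\Omega$ or $R$, compatibly with reduction. We view it as a semisimple representation of $W_E$. For unitary groups and odd special orthogonal groups, the parameter of $\pi(\psi,\epsilon)$ in characteristic zero is $\lambda_\psi$. This is proved in \cite{Pe} under unramifiedness assumptions, and in general in \cite{DvHKZ} and \cite{SW}. We use these results only in the next statement.

\stat{Corollary}{Let $G$ be a unitary group or an odd special orthogonal group, and let $\lambda$ be a semisimple $R$-representation of $W_E$. The number of irreducible $R$-representations of $G$ with Fargues--Scholze parameter $\lambda$ is
$$\sum_{\phi\,:\,\lambda_\phi=\lambda}\#\{\epsilon:A_\phi\to\{\pm1\}\ ;\ \epsilon(z_\phi)=e\},$$
where $\phi$ runs over the parameters over $R$ of the type of $G$.}
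The reduction of $\lambda_{\phi^\natural}$ is $\lambda_\phi$. So $\bar\pi(\phi,\epsilon)$ has parameter $\lambda_\phi$, and the formula follows from the theorem.

\end{document}
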